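\documentclass[12pt]{amsart}
\usepackage[top=30truemm,bottom=30truemm,left=25truemm,right=25truemm]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\D}{\mathbb D}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ric}{Ric}

\begin{document}
\title[K\"ahler-Einstein metrics on hyperbolic manifolds]{Complete K\"ahler-Einstein metrics on complete Kobayashi hyperbolic manifolds and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every taut complex manifold carries a canonical K\"ahler-Einstein metric of negative Ricci curvature, and that this metric is complete when the manifold is complete Kobayashi hyperbolic. The manifold is not assumed to be compact, K\"ahler or Stein. As applications, we obtain complete K\"ahler-Einstein metrics on all complete Hermitian manifolds with holomorphic sectional curvature at most $-1$, and we show that meromorphic functions separate the points of a complete hyperbolic manifold.
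\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By the uniformization theorem, a hyperbolic Riemann surface has a complete metric of constant negative curvature. In higher dimension, the corresponding metrics are obtained from the complex Monge-Amp\`ere (CMA for short) equation. Aubin \cite{Aub78} and Yau \cite{Yau78} constructed K\"ahler-Einstein metrics on compact manifolds with ample canonical bundle. Complete ones were then found on bounded pseudoconvex domains by Cheng-Yau \cite{CY80} and Mok-Yau \cite{MY83}, on certain quasi-projective manifolds by R.~Kobayashi \cite{RK84} and Tian-Yau \cite{TY87}, and on complete K\"ahler manifolds with negatively pinched holomorphic sectional curvature by Wu-Yau \cite{WY20}.

S.~Kobayashi's conjecture predicted that, on a compact manifold, hyperbolicity alone makes the canonical bundle ample. It was recently proved for K\"ahler manifolds by OpenAI \cite{OAI26}, and for all compact complex manifolds by Li-Sun-Wang-Zhou \cite[Theorem 9.4]{LSWZ26} and Qin-Tian \cite{QT26}. See also Zhang \cite{Zha26} for a volume Schwarz lemma in this direction. This leaves the non-compact problem: \emph{does every complete hyperbolic manifold admit a complete K\"ahler-Einstein metric?} As far as we know, it was not even known whether such a manifold is K\"ahler.

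In this paper we answer the question affirmatively. The plan resembles that of Li-Wang-Zhou \cite{LWZ23} on compact Hermitian manifolds. Starting from a closed form that need not be semi-positive, on a manifold that need not be K\"ahler, one solves a degenerate CMA equation with bounded potentials, and then uses the equation to obtain a K\"ahler current.

Let $X$ be a connected complex manifold of dimension $n\geq1$, with an arbitrary Hermitian metric $\omega$. A \emph{disc} is a holomorphic map $f:\D\to X$ from the unit disc, and $f(0)$ is its center. The manifold $X$ is \emph{taut} if every sequence of discs has a subsequence which converges locally uniformly or is compactly divergent. It is \emph{complete hyperbolic} if the Kobayashi pseudodistance $k_X$ is a complete distance. In that case closed $k_X$-balls are compact and $X$ is taut, see \cite{Kob98}.

Put $dd^c=i\partial\bar\partial$ and $\beta=-\Ric(\omega)=dd^c\log\det\omega$. We study the equation
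\begin{equation}\label{CMA}
(\beta+dd^c\varphi)^n=e^{\varphi}\omega^n,\qquad \varphi\in \mathrm{PSH}(X,\beta)\cap L^\infty_{\rm loc}(X),
\end{equation}
in the sense of Bedford-Taylor \cite{BT82}. A \emph{subsolution} is a function in the same class for which the left side is at least the right side. We first solve the equation.

\begin{thm}\label{main1}
Let $X$ be taut. Then \eqref{CMA} has a largest subsolution $\varphi$. It is a solution, and
\[\varphi(x)\geq-\sup\{|f'(0)|^2_\omega: f \text{ is a disc centered at } x\}.\]
\end{thm}

We obtain $\varphi$ as an infimum of supersolutions, which we bound from below by a variational principle for discs.

\begin{rem}
The estimates of \cite{LWZ23} rest on integration over $X$, which is not available here. The use of extremal discs is due to \cite{OAI26}. From that paper we take the functional which combines $|f'(0)|^2$ with a Green integral of the Ricci form, and its variation along a holomorphic frame that is unitary on the boundary. There, extremal discs are found by penalizing a K\"ahler area on a compact manifold. We use a penalty that involves only boundary values, so that nothing needs to be known about the geometry of $X$ at infinity.
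\end{rem}

Second, we prove that the solution is smooth.

\begin{thm}\label{main2}
Let $X$ be taut. Then $g=\beta+dd^c\varphi$ is a smooth K\"ahler metric with $\Ric(g)=-g$. It is independent of $\omega$ and invariant under biholomorphisms.
\end{thm}

Bounded solutions of the CMA equation need not be smooth in general. We show that $g$ is a K\"ahler current by bounding its Green integral over a disc from below by a power of $|f'(0)|$, and then lowering the exponent to $2$ by an iteration.

\begin{rem}
For compact $X$, Theorem \ref{main2} and Kodaira's embedding theorem recover the ampleness theorems quoted above. For non-compact $X$, tautness cannot be replaced by hyperbolicity. Indeed, let $X$ be the unit disc bundle of a Hermitian line bundle of degree at least $2$ over a curve of genus $2$. Its closure contains no entire curve, so $X$ is hyperbolic by Brody's lemma. But $K_X$ has degree at most $0$ on the zero section.
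\end{rem}

Our third theorem settles the problem stated above. Let $d_g$ be the distance of $g$.

\begin{thm}\label{main3}
Let $X$ be complete hyperbolic. Then $g$ is complete, and it is the only complete K\"ahler metric on $X$ with $\Ric(g)=-g$. Moreover, there are $C>0$ and $\alpha\in(0,1)$, depending only on $n$, such that
\[k_X\leq C\,(d_g^{\alpha}+d_g).\]
\end{thm}

The first application concerns negative curvature.

\begin{thm}\label{main4}
Suppose that $X$ has a complete Hermitian metric whose Chern holomorphic sectional curvature is at most $-1$. Then $X$ has a unique complete K\"ahler metric $g$ with $\Ric(g)=-g$.
\end{thm}

\begin{rem}
For K\"ahler metrics on compact manifolds this is due to Wu-Yau \cite{WY16} and Tosatti-Yang \cite{TY17}. In the non-compact case, Wu-Yau \cite{WY20} assume that the metric is K\"ahler and that its holomorphic sectional curvature is also bounded from below. Huang-Lee-Tam-Tong \cite{HLTT19} allow certain Hermitian metrics, under further conditions on the torsion and on an exhaustion function. Under its stronger hypothesis, \cite{WY20} also shows that $g$ has bounded curvature and is equivalent to the given metric. We make no such claim.
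\end{rem}

The second application concerns function theory.

\begin{thm}\label{main5}
Let $X$ be complete hyperbolic and $Z\subset X$ finite. For all large $m$, the holomorphic sections of $K_X^{\otimes m}$ realize arbitrary $1$-jets at the points of $Z$. In particular, meromorphic functions on $X$ separate points and give local coordinates everywhere.
\end{thm}

\section{Preliminaries}

From now on $X$ is taut, and $\dist$ is the distance of $\omega$. We identify a real $(1,1)$-form $h=i\sum h_{j\bar k}dw_j\wedge d\bar w_k$ with the Hermitian form $h(v)=\sum h_{j\bar k}v_j\bar v_k$. Lengths are measured by $h(v)^{1/2}$. On $\C^n$ we put $\Delta=\sum\partial_j\partial_{\bar j}$. A function \emph{touches} another one \emph{from above} at a point if it is at least as large near the point and equal to it there. Touching from below is defined likewise.

\subsection{Discs and sprays}
For compact $K\subset X$, the set $\mathcal F_K$ of discs centered in $K$ is compact. We write $f_r(z)=f(rz)$. Let $dA$ be the area measure divided by $\pi$, let $P_z$ be the Poisson integral at $z\in\D$, and put $G(z,w)=\log|(1-\bar wz)/(z-w)|^2$. The Poisson-Jensen formula reads
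\begin{equation}\label{PJ}
P_zu-u(z)=\int_\D G(z,w)\,u_{w\bar w}\,dA(w).
\end{equation}

\begin{lem}\label{propagate}
Let $K\subset X$ be compact and $\eta>0$. There is $\eta'\in(0,\eta)$ with the following property. If a holomorphic map $\{\operatorname{Re}w>0\}\to X$ stays within distance $\eta'$ of a point $x\in K$ on $\{|w-\frac14|<\frac18\}$, then it stays within distance $\eta$ of $x$ on $[\frac14,1]$.
\end{lem}
\begin{proof}
By tautness, counterexamples with $\eta'\to0$ would have a locally uniformly convergent subsequence. The limit is constant on an open set, hence constant, which is a contradiction.
\end{proof}

A \emph{spray} is a holomorphic map $F:\D\times\{t\in\C^n:|t|<t_0\}\to X$ such that $\partial_tF$ is everywhere invertible. Its \emph{core} is $f=F(\cdot,0)$. We denote by $V(z,t)$ the logarithm of the Gram determinant of $\partial_{t_1}F,\dots,\partial_{t_n}F$ with respect to $\omega$. Then $dd^cV=F^*\beta$. For a bounded holomorphic function $b$ on $\D$ and small $t$ we put
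\[f^{b,t}(z)=F(z,b(z)t).\]

\subsection{Subsolutions and supersolutions}
In a chart, with $u=\varphi+\log\det\omega$, equation \eqref{CMA} becomes $\det(u_{j\bar k})=e^u$. We use the following characterization.

\begin{lem}[\cite{EGZ11,GLZ19}]\label{visc}
A locally bounded upper semi-continuous function $\varphi$ is a subsolution if and only if, whenever a smooth $\chi$ touches it from above at $x$, we have $\beta+dd^c\chi>0$ and $(\beta+dd^c\chi)^n\geq e^\chi\omega^n$ at $x$. In that case the absolutely continuous part $g_{ac}$ of $\beta+dd^c\varphi$ satisfies $g_{ac}^n\geq e^\varphi\omega^n$ almost everywhere.
\end{lem}

A \emph{piece} consists of an open set $O_i\Subset X$, a smooth function $\psi_i$ and a Hermitian metric $h_i$ on $O_i$ such that
\begin{equation}\label{piece}
\beta+dd^c\psi_i\leq h_i,\qquad h_i^n\leq e^{\psi_i}\omega^n,
\end{equation}
and which is of one of two types.
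\begin{itemize}
\item[(I)] Both $\psi_i$ and the metric $h_i$ extend smoothly to a neighborhood of $\overline O_i$.
\item[(II)] $O_i=\{|w|<1\}$ is relatively compact in a chart, $h_i=M(1-|w|^2)^{-2}\omega$, and $\psi_i=n\log(M(1-|w|^2)^{-2})$.
\end{itemize}
In (II), condition \eqref{piece} holds for every sufficiently large constant $M$.

Let $\mathcal S$ be the set of functions $\psi(x)=\min\{\psi_i(x):x\in O_i\}$, formed from finitely many pieces, such that $\psi<\psi_i$ on $\partial O_i$ for each piece of type (I). Here $\min\emptyset=+\infty$. Each $\psi\in\mathcal S$ is a continuous function $X\to(-\infty,+\infty]$, and $O_\psi:=\{\psi<+\infty\}$ is relatively compact. The class $\mathcal S$ is stable under finite minima.

A piece is \emph{active} at $x\in O_i$ if $\psi_i(x)=\psi(x)$. A piece of type (I) is active only on a compact subset of $O_i$. Together with the formula in (II), this gives $c_\psi>0$ such that
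\begin{equation}\label{active}
h_i(x)\geq c_\psi\min\{1,\dist(x,X\setminus O_\psi)\}^{-2}\,\omega(x)\quad\text{if the piece $i$ is active at $x$}.
\end{equation}

\subsection{Three classical theorems}
We shall need the following results.

\begin{thm}[{\cite{Siu76}, \cite[Section 3.3]{For17}}]\label{tube}
Let $\pi:Y\to Z$ be a holomorphic submersion onto a Stein manifold, with a holomorphic section $\sigma$. Then there is a fiber preserving biholomorphism from a neighborhood of the zero section of $\sigma^*\ker d\pi$ onto a neighborhood of $\sigma(Z)$, which takes the zero section to $\sigma$.
\end{thm}

\begin{thm}[\cite{WM57}]\label{WM}
Let $M$ be a measurable Hermitian matrix function on $\partial\D$, bounded below by a positive multiple of the identity, with $\log\det M\in L^1$. Then there is a bounded holomorphic $S:\D\to GL_n(\C)$ such that $S^*MS=\mathrm{Id}$ almost everywhere on $\partial\D$ and $\log|\det S(z)|=P_z\log|\det S|$.
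\end{thm}

\begin{thm}[\cite{BP87}]\label{BP}
Let $J\not\equiv-\infty$ be upper semi-continuous and bounded above on a closed subset of a Hilbert space, and let $\delta>0$. Then there is a vector $a_*$ such that $J-\delta\|\cdot-a_*\|^2$ attains its maximum at a point where $J\geq\sup J-\delta$.
\end{thm}

\section{Weak solutions to the degenerate CMA equation}

\subsection{A variational principle for discs}
Fix $\psi\in\mathcal S$. Let $\mathcal A_\psi$ be the set of discs $f$ which are holomorphic near $\overline\D$ and satisfy $f(\partial\D)\subset O_\psi$. For such discs put
\[C_z(f)=\int_\D G(z,\cdot)\,\beta(f')\,dA+P_z(\psi\circ f).\]

\begin{prop}\label{local}
There is $C_\psi>0$ with the following property. Let $\nu$ be a probability measure with compact support in $\D$, and let $K\subset X$ be compact. Let $\Lambda$ be an upper semi-continuous function on the space of discs, with values in $[-\infty,+\infty)$ and equal to $-\infty$ outside $\mathcal F_K$. Put
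\[\Phi(f)=\Lambda(f)-\int C_z(f)\,d\nu(z).\]
Let $f^\circ\in\mathcal A_\psi$ satisfy $\Phi(f^\circ)>-\infty$, and let $0<\delta\leq1$. Then there are a number $I\geq1$ and a spray $F$ with core $f$ such that:
\begin{itemize}
\item[(i)] $f_r\in\mathcal A_\psi$ for $r$ close to $1$, and $C_z(f_r)$ converges locally uniformly in $z$ as $r\to1$. If the limit is denoted by $C_z(f)$, then $\Phi(f)\geq\Phi(f^\circ)+\delta(I-2)$.
\item[(ii)] $V(z,0)\geq-C_z(f)-E(z)$, where $E\geq0$ and $\int E\,d\nu\leq3n\log(1+(C_\psi\delta)^{1/3}I)$.
\item[(iii)] For every bounded holomorphic $b$, the function
\[t\mapsto\Lambda(f^{b,t})+\int V(z,b(z)t)\,d\nu(z)\]
is touched from above at $0$ by a $C^2$ function whose Levi form at $0$ is at most $|t|^2\int P_z|b|^2\,d\nu(z)$.
\end{itemize}
\end{prop}

\begin{proof}
Let $\hat\nu=\int P_z\,d\nu(z)$. It is a probability measure on $\partial\D$ with a smooth positive density.

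\smallskip
\noindent\textbf{Step 1. Coordinates along $f^\circ(\partial\D)$.}
The diagonal of $X\times\overline X$ is totally real, so it has a Stein neighborhood $Z$ \cite{Gra58}. Apply Theorem \ref{tube} to $Z\times X\to Z$ and the section given by $(x,x')\mapsto x$. We get a holomorphic map $\mathcal E(x,x',v)\in X$, defined for small $v\in T_xX$, which is biholomorphic in $v$ and satisfies $\mathcal E(x,x',0)=x$.

The bundle $(f^\circ)^*TX$ is trivial near $\overline\D$. Approximating a continuous unitary frame on $\partial\D$ by Laurent polynomials, we find a holomorphic frame $e(z)$ near $\partial\D$ with $\frac12|a|\leq|e(z)a|_\omega\leq2|a|$ for $a\in\C^n$. Put
\[\Theta(z,a)=\mathcal E\big(f^\circ(z),f^\circ(1/\bar z),r_0\,e(z)a\big).\]
Since $\overline O_\psi$ is compact, we can choose $r_0>0$ and $L\geq1$, depending only on $\psi$, such that $\Theta$ is holomorphic near $\partial\D\times\{|a|\leq1\}$ and
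\[\Theta(z,0)=f^\circ(z),\qquad L^{-1}|a-a'|\leq\dist(\Theta(z,a),\Theta(z,a'))\leq L|a-a'|.\]

Let $\eta'$ be given by Lemma \ref{propagate} for $\overline O_\psi$ and $\eta=1/(8L)$. Put $\eps=(\eta'/2L)^2$, which depends only on $\psi$, and
\[\varrho(\zeta)=\eps\min\{1,\dist(f^\circ(\zeta),X\setminus O_\psi)\},\qquad\zeta\in\partial\D.\]
The points $\Theta(\zeta,a)$ with $|a|\leq2\varrho(\zeta)$ form a compact subset of $O_\psi$. By \eqref{active}, if the piece $i$ is active at such a point, then
\begin{equation}\label{dominate}
4|v|^2/\varrho(\zeta)^2\leq C_\psi\,h_i(\partial_a\Theta\cdot v),\qquad v\in\C^n,
\end{equation}
with $C_\psi$ depending only on $\psi$. Choose $\ell>0$ so small that $\Theta$ has the above properties over a neighborhood of the closure of
\[A=\{e^{-\ell}\leq|z|<1\},\]
and that $\dist(f^\circ(\zeta e^{-\ell w}),f^\circ(\zeta))<\eta'/2$ for $\zeta\in\partial\D$ and $|w|\leq1$.

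\smallskip
\noindent\textbf{Step 2. A complete space of discs.}
Let $\mathcal K$ be the set of $f\in\mathcal F_K$ such that $f(z)=\Theta(z,a(z))$ on $A$, where $|a|\leq\frac12$ on $A$ and the boundary values satisfy $|a|\leq\varrho$ almost everywhere on $\partial\D$. These boundary values determine $f$, so we regard $\mathcal K$ as a subset of $L^2(\hat\nu,\C^n)$. Their Fourier coefficients are the Laurent coefficients of $a$. Since $\mathcal F_K$ is compact, it follows that $\mathcal K$ is closed in $L^2$, and that convergence in $\mathcal K$ implies locally uniform convergence on $\D$.

\noindent\textbf{Claim.} For every $f\in\mathcal K$ we have $|a|\leq\frac14$ on $A$.

By the two constants theorem, $|a(\zeta e^{-\ell w})|\leq\sqrt\eps\leq\frac14$ for $0<\operatorname{Re}w\leq\frac12$. Hence Lemma \ref{propagate} applies to $w\mapsto f(\zeta e^{-\ell w})$ and $x=f^\circ(\zeta)$. It gives $\dist(f,f^\circ)\leq2\eta$ at $\zeta e^{-\ell w}$ for $w\in[\frac14,1]$. The Claim follows.

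Next we extend $C_z$ to $\mathcal K$. The function $v(z,a)=\log\det(\Theta(z,\cdot)^*\omega)$ satisfies $dd^cv=\Theta^*\beta$. Take a cutoff $\theta$ which equals $1$ near $\partial\D$ and vanishes near $\{|z|\leq e^{-\ell}\}$. Write $v_f(z)=\theta(z)v(z,a(z))$, and put
\begin{equation}\label{extend}
C_z(f)=P_z(\psi\circ f+v_f)-v_f(z)+\int_\D G(z,w)\big(\beta(f')-(v_f)_{w\bar w}\big)\,dA(w).
\end{equation}
The last integrand is supported in a fixed compact subset of $\D$. So $\int C_z\,d\nu$ is bounded and continuous on $\mathcal K$. By \eqref{PJ}, formula \eqref{extend} agrees with the earlier definition for discs holomorphic near $\overline\D$.

If $f\in\mathcal K$, then $f_r=\Theta(\cdot,a_r)$ on the support of $\theta$, with $a_r(z)=a(rz)+O(1-r)$. Since $|a|$ is subharmonic and $\varrho$ is continuous, $|a_r|\leq2\varrho$ on $\partial\D$ for $r$ close to $1$. Thus $f_r\in\mathcal A_\psi$. Bounded convergence in \eqref{extend} gives $C_z(f_r)\to C_z(f)$ locally uniformly.

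\smallskip
\noindent\textbf{Step 3. Choice of $f$.}
For discs in $\mathcal K$ put
\[y=1-|a|^2/\varrho^2\ \text{ on }\partial\D,\qquad I(f)=\int y^{-1}\,d\hat\nu.\]
The function $J=\Phi-\delta I$ is upper semi-continuous and bounded above on $\mathcal K$, and $J(f^\circ)=\Phi(f^\circ)-\delta$. Let $f$ be the maximizer of $J-\delta\|a-a_*\|^2$ given by Theorem \ref{BP}, and let $I=I(f)<\infty$. Then (i) holds.

\smallskip
\noindent\textbf{Step 4. Construction of the spray.}
Glue $\{|z|>e^{-\ell}\}\times\{|s|<\frac14\}\subset\C\times\C^n$ to $\{|z|<e^{-\ell/2}\}\times X$ by the map $(z,s)\mapsto(z,\Theta(z,a(z)+s))$. The gluing map has closed graph, so the result is a complex manifold. It submerges onto $\C$, and has a section given by $0$ on the first part and by $f$ on the second.

Vector bundles on $\C$ are trivial. Hence Theorem \ref{tube} gives a spray $F_0$ with core $f$ such that
\[F_0(z,t)=\Theta(z,a(z)+s(z,t))\quad\text{for }z\in A,\]
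where $s$ is holomorphic near $\overline A\times\{0\}$, $s(z,0)=0$, and $\partial_ts$ is invertible. This formula also defines $F_0(\zeta,\cdot)$, and the associated function $V_0(\zeta,\cdot)$, for almost every $\zeta\in\partial\D$.

Let $i(\zeta)$ be the first piece active at $f(\zeta)$. Apply Theorem \ref{WM} to the Hermitian forms
\[M(\zeta):t\mapsto\big(1+C_\psi\delta\,y(\zeta)^{-3}\big)\,h_{i(\zeta)}\big(\partial_tF_0(\zeta,0)t\big),\]
and put $F(z,t)=F_0(z,S(z)t)$. Then $V(z,t)=V_0(z,S(z)t)+\log|\det S(z)|^2$, and $\|S\|=O(y^{3/2})$ on $\partial\D$. The implied constants here and below may depend on all the data.

Fix $b$. The disc $f^{b,t}$ has coordinate $a^t=a+s(\cdot,bSt)$. For small $t$ we have $|a^t|\leq\frac12$ on $A$ by the Claim, and $y^t:=1-|a^t|^2/\varrho^2\geq y/2$ on $\partial\D$. Hence $f^{b,t}\in\mathcal K$, unless its center leaves $K$, in which case $\Lambda(f^{b,t})=-\infty$.

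Near $\partial\D$, the difference $V_0(\cdot,bSt)-v_{f^{b,t}}$ is the bounded harmonic function $\log|\det(\partial_ts)(\cdot,bSt)|^2$. Applying \eqref{PJ} to this difference, we get from \eqref{extend} that
\begin{equation}\label{costF}
C_z(f^{b,t})=P_z\big(\psi\circ f^{b,t}+V(\cdot,bt)\big)-V(z,b(z)t).
\end{equation}

On $\partial\D$, the equality $S^*MS=\mathrm{Id}$ and \eqref{piece} give
\[\psi\circ f+V(\cdot,0)\geq-n\log(1+C_\psi\delta y^{-3}).\]
So (ii) follows from \eqref{costF} with $E(z)=nP_z\log(1+C_\psi\delta y^{-3})$. The bound for $\int E\,d\nu$ comes from $1+x^3\leq(1+x)^3$ and Jensen's inequality.

\smallskip
\noindent\textbf{Step 5. The second variation.}
Put
\[Q(t)=\int\Big(\psi_{i(\zeta)}(f^{b,t}(\zeta))+V_0(\zeta,bSt)+\frac{\delta}{y^t}+\delta|a^t-a_*|^2\Big)d\hat\nu(\zeta).\]
The points $f(\zeta)$ with $i(\zeta)=i$ lie in a compact subset of $O_i$, and all $t$-derivatives of $a^t$ are $O(y^{3/2})$. So $Q$ is $C^2$ near $0$, and we may differentiate twice under the integral.

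The Levi form of $(1-|a|^2/\varrho^2)^{-1}+|a-a_*|^2$, as a function of $a$, is at most $4\varrho^{-2}y^{-3}$ times the Euclidean form. By \eqref{piece}, \eqref{dominate} and the choice of $M$, the Levi form of $Q$ at $0$ is therefore at most $|t|^2\int|b|^2d\hat\nu$.

Finally, $\psi\leq\psi_{i(\zeta)}$, with equality at $f(\zeta)$. By \eqref{costF} and the maximality of $f$, the function in (iii) is touched from above at $0$ by $Q$ plus a constant.
\end{proof}

\subsection{The lower bound for supersolutions}
The error in Proposition \ref{local}(ii) is logarithmic in $I$, whereas the gain in (i) is linear. This gives the following estimate.

\begin{prop}\label{lower}
Let $x\in X$, and let $R$ be the supremum of $|f'(0)|_\omega^2$ over discs centered at $x$. Then $\psi(x)\geq-R$ for all $\psi\in\mathcal S$.
\end{prop}
\begin{proof}
We may assume that $x\in O_\psi$. In Proposition \ref{local}, let $\nu$ be the Dirac mass at $0$, let $K=\{x\}$, and let $\Lambda(f)=|f'(0)|^2_\omega$ on $\mathcal F_K$.

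For $b(z)=z$ we have $(f^{b,t})'(0)=f'(0)+\partial_tF(0,0)t$. So (iii) gives $|\partial_tF(0,0)t|_\omega\leq|t|$, and hence $V(0,0)\leq0$. By (i) and (ii),
\[\Phi(f^\circ)\leq R+3n\log\big(1+(C_\psi\delta)^{1/3}I\big)-\delta(I-2).\]
For $\delta=1$ the right side is bounded above independently of $I$. Thus $m:=\sup_{\mathcal A_\psi}\Phi$ is finite.

Now choose $f^\circ$ with $\Phi(f^\circ)\geq m-\delta$. Since $\Phi(f)=\lim\Phi(f_r)\leq m$, (i) gives $I\leq3$. Letting $\delta\to0$, we obtain $m\leq R$. The constant disc at $x$ has $\Phi=-\psi(x)$.
\end{proof}

\subsection{The maximal solution}
\begin{proof}[Proof of Theorem \ref{main1}]
Put $\varphi=\inf_{\psi\in\mathcal S}\psi$. This function is upper semi-continuous. It is locally bounded above because of the pieces of type (II), and locally bounded below by Proposition \ref{lower} and tautness. Since $\mathcal S$ is stable under minima, Lindel\"of's theorem gives a sequence in $\mathcal S$ which decreases pointwise to $\varphi$.

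Suppose that a smooth $\chi$ touches $\varphi$ from above at $x$ and violates the condition of Lemma \ref{visc}. Then there is a Hermitian metric $h$ near $x$ with $h>\beta+dd^c\chi$ and $h^n<e^\chi\omega^n$. Take coordinates $w$ centered at $x$. For small $r,\eps>0$, the function $\chi_1=\chi+\eps(|w|^2-r^2/2)$ defines a piece of type (I) on $\{|w|<r\}$, and $\chi_1>\varphi$ on $\{|w|=r\}$. By compactness, some $\psi\in\mathcal S$ satisfies $\psi<\chi_1$ on this sphere. Adding the new piece to $\psi$, we get an element of $\mathcal S$ which is smaller than $\varphi$ at $x$. This is absurd, so $\varphi$ is a subsolution.

Let $\varphi'$ be any subsolution and let $\psi\in\mathcal S$. The function $\varphi'-\psi$ attains its maximum $m$ at a point of $O_\psi$. If the piece $i$ is active there, then $\psi_i+m$ touches $\varphi'$ from above. Lemma \ref{visc} and \eqref{piece} give $m\leq0$. Hence $\varphi'\leq\varphi$.

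Finally, let $B$ be a ball relatively compact in a chart, and put $u=\varphi+\log\det\omega$. Choose smooth functions on $\partial B$ decreasing to $u$. By \cite{CKNS85}, they are the boundary values of smooth plurisubharmonic solutions of $\det(v_{j\bar k})=e^v$ on $B$. By the comparison principle, these solutions decrease to a bounded solution $v\geq u$, whose upper limits on $\partial B$ are at most $u$. Replacing $u$ by $v$ in $B$ gives a subsolution on $X$. By maximality $v=u$, so $\varphi$ solves \eqref{CMA}.
\end{proof}

\section{Regularity of the solution}

Let $g=\beta+dd^c\varphi$. We choose a Borel representative of $g_{ac}$ which is positive and satisfies $g_{ac}^n\geq e^\varphi\omega^n$ everywhere. Since $g$ has locally bounded potentials, $f^*g$ is a well defined positive measure for every disc $f$. We normalize it to equal $g(f')\,dA$ when $g$ is smooth, and put
\[T_z(f)=\int_\D G(z,\cdot)\,f^*g,\qquad T_\nu(f)=\int T_z(f)\,d\nu(z).\]
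For a spray $F$ put
\[U=\varphi\circ F+V,\]
and let $H(z,t)$ be the Gram matrix of $\partial_tF$ with respect to $g_{ac}$. Then $U$ is plurisubharmonic, $dd^cU=F^*g$, and
\begin{equation}\label{detH}
\log\det H\geq U.
\end{equation}
For a positive definite matrix $H$ we write
\[N(H)=\tr H-n-\log\det H\geq0.\]
Since $x-1-\log x\geq(1-x)^2/2$ on $(0,1]$, the smallest eigenvalue satisfies
\begin{equation}\label{eigen}
-\log\lambda_{\min}(H)\leq N(H)+\sqrt{2N(H)}.
\end{equation}

\subsection{Almost extremal discs}
\begin{prop}\label{extremal}
Let $\nu\neq0$ be a finite positive measure with compact support in $\D$. Assume that $\nu$ is rotation invariant or that $\varphi$ is continuous. Let $\Gamma$ be a continuous real function on some $\mathcal F_K$, extended by $-\infty$. Suppose that $\Gamma-T_\nu>m$ at some disc holomorphic near $\overline\D$. Then for every $\eps>0$ there are a spray $F$ with core $f$ and a number $\tau\geq T_\nu(f)$ such that:
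\begin{itemize}
\item[(a)] $\Gamma(f)-\tau>m$.
\item[(b)] $\int\max\{-U(z,0),0\}\,d\nu(z)\leq\tau+\eps$.
\item[(c)] For every bounded holomorphic $b$, the function
\[t\mapsto\Gamma(f^{b,t})+\int U(z,b(z)t)\,d\nu(z)\]
is touched from above at $0$ by a $C^2$ function whose Levi form at $0$ is at most $|t|^2\int P_z|b|^2\,d\nu(z)$.
\end{itemize}
\end{prop}
\begin{proof}
By scaling, we may assume that $\nu$ is a probability measure. Put $\Lambda(f)=\Gamma(f)+\int\varphi\circ f\,d\nu$. For $\psi\in\mathcal S$ and $f\in\mathcal A_\psi$, formula \eqref{PJ} gives
\begin{equation}\label{CT}
C_z(f)-\varphi(f(z))=T_z(f)+P_z\big((\psi-\varphi)\circ f\big)\geq T_z(f).
\end{equation}
So $\Phi\leq\sup\Gamma$ on $\mathcal A_\psi$. By monotone convergence, we can choose $\psi$ with $\sup_{\mathcal A_\psi}\Phi>m$.

Apply Proposition \ref{local} with small $\delta$, and with $\Phi(f^\circ)$ within $\delta$ of this supremum. Circle means of the quasi-subharmonic function $\varphi\circ f$ are continuous in the radius. So, under either hypothesis, $\Phi(f_r)\to\Phi(f)$. As before this gives $I\leq3$. For small $\delta$ we therefore have $\Phi(f)>m$ and $\int E\,d\nu\leq\eps$.

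Put $\tau_z=C_z(f)-\varphi(f(z))$ and $\tau=\int\tau_z\,d\nu$. Applying \eqref{CT} to $f_r$ at $z/r$ and letting $r\to1$, we get $\tau_z\geq T_z(f)\geq0$. Now (a) is the inequality $\Phi(f)>m$, (b) follows from $U(z,0)\geq-\tau_z-E(z)$, and (c) is Proposition \ref{local}(iii).
\end{proof}

\subsection{A lower bound for the Green integral}
Let $\mu=G(0,\cdot)\,dA$. It is a rotation invariant probability measure on $\D$, and $\int\log|z|^{-2}d\mu=2$.

\begin{lem}\label{mu}
Let $\delta_0$ be the Dirac mass at $0$. For $0<r<1$ put $\mu_r=r^{-2}\log^+(r^2/|z|^2)\,dA$. This is the image of $\mu$ under $z\mapsto rz$, and for $\nu=(1-\lambda)\delta_0+\lambda\mu_r$ with $0<\lambda<1$ we have
\[(1-\lambda)T_0\leq T_\nu\leq T_0.\]
\end{lem}
\begin{proof}
The first statement is a change of variables. The inequalities hold because $z\mapsto T_z(f)$ is non-negative and superharmonic.
\end{proof}

By Jensen's formula in $\C^n$, there is a rotation invariant, absolutely continuous probability measure $m_\eta$ on $\{|t|<\eta\}$ such that
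\begin{equation}\label{sphere}
\big(\text{mean of $u$ on }\{|t|=\eta\}\big)-u(0)\geq\frac{\eta^2}{n}\int(\Delta u)_{ac}\,dm_\eta
\end{equation}
for subharmonic $u$, with equality when $u$ is smooth.

Given a spray $F$ with core $f$, define $c\in\C^n$ by
\[\partial_tF(0,0)\,c=f'(0).\]
For $b=1$ and $b=z$ put $H_b(z,t)=|b(z)|^2H(z,b(z)t)$, and
\[\mathcal N_b=\limsup_{\eta\to0}\iint N(H_b)\,d\mu_r\,dm_\eta.\]

\begin{lem}\label{area}
For $b=1$ and $b=z$ we have $T_0(f)\geq r^2|c|^2\exp\big(-\mathcal N_b-\sqrt{2\mathcal N_b}\big)$.
\end{lem}
\begin{proof}
Write $(f^{b,t})'(z)=(\partial_tF)(z,b(z)t)\,c_b(z,t)$. The map $c_b$ is holomorphic, and $c_b(0,0)=c$. Let $q(t)$ be the mean of $U(z,b(z)t)$ over $|z|=r$, minus its value at $z=0$. Then $q(0)\leq T_0(f)$. Since $q$ is a difference of locally bounded plurisubharmonic functions, $\int q\,dm_\eta\to q(0)$.

The map $(z,t)\mapsto f^{b,t}(z)$ is a submersion for $z\neq0$, and $g\geq g_{ac}$. The Poisson-Jensen formula on $\{|z|<r\}$ therefore gives
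\[\int q\,dm_\eta\geq r^2\iint g_{ac}\big((f^{b,t})'\big)\,d\mu_r\,dm_\eta\geq r^2\iint\lambda_{\min}(H_b)\,|c_b|^2\,d\mu_r\,dm_\eta.\]
By plurisubharmonicity, the mean of $\log|c_b|^2$ is at least $\log|c|^2$. The lemma now follows from Jensen's inequality and \eqref{eigen}.
\end{proof}

Let $q\geq1$. We call $\Gamma$ a \emph{gain of degree $q$} if $\Gamma(f)=\gamma(f'(0))^q$ on some $\mathcal F_K$, where $\gamma$ is a continuous semi-positive Hermitian form on $TX|_K$.

Apply Proposition \ref{extremal} to such a gain and a probability measure $\nu$. In (c) with $b=z$, the integral is plurisubharmonic in $t$. Hence
\begin{equation}\label{vertical}
\text{the Levi form of }t\mapsto\Gamma(f^{z,t})\text{ at $0$ is at most }|t|^2.
\end{equation}
Since $\Gamma(f^{z,\zeta c})=|1+\zeta|^{2q}\Gamma(f)$ for $\zeta\in\C$, this implies
\begin{equation}\label{radial}
q^2\,\Gamma(f)\leq|c|^2.
\end{equation}
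Next let $b=1$ or $b=z$, and suppose that $t\mapsto\Gamma(f^{b,t})$ is smooth near $0$. Taking means over spheres in (c) and using \eqref{sphere}, we get
\begin{equation}\label{trace}
\limsup_{\eta\to0}\iint\tr H_b\,d\nu\,dm_\eta\leq n-\Delta_t\Gamma(f^{b,t})\big|_{t=0}.
\end{equation}

\begin{prop}\label{holder}
There is an integer $p=p(n)\geq2$ such that every gain $\Gamma\leq1$ of degree $p$ satisfies $\Gamma\leq T_0$ on $\mathcal F_K$.
\end{prop}
\begin{proof}
Suppose that $\Gamma>T_0$ at some disc. After a dilation, this disc is holomorphic near $\overline\D$. Take $r=\lambda=\frac12$ in Lemma \ref{mu}, and apply Proposition \ref{extremal} with $m=0$ and $\eps=1$. Then $\tau<\Gamma(f)\leq1$.

For $b=z$, the function $\Gamma(f^{b,t})$ is plurisubharmonic in $t$. So \eqref{trace} gives
\[\limsup_{\eta\to0}\iint\tr H_z\,d\mu_r\,dm_\eta\leq2n.\]
By \eqref{detH}, the submean inequality in $t$, and (b),
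\[-\iint\log\det H_z\,d\mu_r\,dm_\eta\leq\int\big(n\log|z|^{-2}-U(z,0)\big)d\mu_r\leq4n+4.\]
Thus $\mathcal N_z\leq5n+4$. Lemma \ref{area} and \eqref{radial} give a constant $c_n>0$, depending only on $n$, with
\[\Gamma(f)>\tau\geq\tfrac12T_0(f)\geq c_n|c|^2\geq c_np^2\,\Gamma(f).\]
This is impossible if $c_np^2\geq1$.
\end{proof}

\subsection{The solution defines a K\"ahler current}
\begin{prop}\label{current}
Near every point, $g$ dominates a smooth Hermitian metric.
\end{prop}
\begin{proof}
Let $K=\{|w|\leq1\}$ be a closed ball in a chart. For $f\in\mathcal F_K$, use the Euclidean norm of the chart to define
\[v=f'(0),\qquad d=1-|w(f(0))|^2,\qquad\rho=|v|^2/d^2.\]
For $k\geq0$ put $\alpha_k=(p-1)2^{-k}$, and consider the gains of degree $1+\alpha_k$ given by
\[\Gamma_k=\gamma_k\,d^{2p-2\alpha_k}|v|^{2+2\alpha_k}=\gamma_k\,d^{2p+2}\rho^{1+\alpha_k}.\]
Here $\gamma_0\in(0,1]$ is chosen so that $\Gamma_0\leq1$ on $\mathcal F_K$. For $k\geq1$ we set
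\[1-\lambda_k=(1+\alpha_k)^{-1},\qquad\rho_k=\kappa\alpha_k^3,\qquad\gamma_k=(1-\lambda_k)\,\rho_k^{\alpha_k}\,\gamma_{k-1}.\]
The constant $\kappa=\kappa(n)\in(0,p^{-3})$ will be fixed below. Since $\sum\alpha_k(1+|\log\alpha_k|)<\infty$, the numbers $\gamma_k$ decrease to a limit $\gamma_\infty>0$.

\noindent\textbf{Claim.} $\Gamma_k\leq T_0$ on $\mathcal F_K$ for every $k$.

The case $k=0$ is Proposition \ref{holder}. Suppose that the Claim holds for $k-1$ and fails for $k$. Take $\nu$ as in Lemma \ref{mu}, with $\lambda=\lambda_k$ and $r^2=(1+\alpha_k)^{-1/2}$. After a dilation, Proposition \ref{extremal} applies to $\Gamma_k$, with $m=0$ and $\eps=\rho_k$. The resulting disc $f$ satisfies $\Gamma_k(f)>\tau\geq T_\nu(f)$. In particular $d>0$ and $v\neq0$.

If $\rho\geq\rho_k$, then, as $\alpha_{k-1}=2\alpha_k$,
\[\Gamma_k(f)\leq(1-\lambda_k)\Gamma_{k-1}(f)\leq(1-\lambda_k)T_0(f)\leq T_\nu(f),\]
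which is false. Hence $\tau<\Gamma_k(f)\leq\rho<\rho_k$.

Write $s_j=\partial_{t_j}F(0,0)$. By \eqref{vertical}, $\Gamma_k(f)|s_j|^2\leq|v|^2$. Now take $b=1$, so that the center moves. In the chart, $(f^{1,t})'(0)$ is holomorphic in $t$, so the logarithm of its norm is plurisubharmonic. Also
\[dd^c\log(1-|w|^2)\geq-(1-|w|^2)^{-2}dd^c|w|^2.\]
At $t=0$ we therefore have
\[\Delta_t\Gamma_k(f^{1,t})\geq\Gamma_k(f)\,\Delta_t\log\Gamma_k(f^{1,t})\geq-2p\,\Gamma_k(f)\sum_j|s_j|^2/d^2\geq-2pn\rho_k.\]
Combining \eqref{trace}, \eqref{detH} and (b), and using $N\geq0$ at $z=0$, we obtain
\[\lambda_k\,\mathcal N_1\leq\limsup_{\eta\to0}\iint N(H_1)\,d\nu\,dm_\eta\leq(2pn+2)\rho_k.\]
So $\mathcal N_1\leq p(2pn+2)\kappa\alpha_k^2$. We fix $\kappa$ so small that this implies
\[\mathcal N_1+\sqrt{2\mathcal N_1}\leq\tfrac12\log(1+\alpha_k)\]
for all $k$. By Lemma \ref{area} and \eqref{radial},
\[\Gamma_k(f)>(1-\lambda_k)T_0(f)\geq(1+\alpha_k)^{-2}|c|^2\geq\Gamma_k(f).\]
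This contradiction proves the Claim.

Letting $k\to\infty$, we get $T_0\geq\gamma_\infty d^{2p}|v|^2$ on $\mathcal F_K$. For small linear discs, this says that the circle means of a local potential of $g$ exceed its central value by at least $\gamma_\infty d^{2p}|v|^2$. Hence $g\geq\gamma_\infty(1-|w|^2)^{2p}dd^c|w|^2$ on the open ball.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Locally $g=dd^cu\geq\eps\,dd^c|w|^2$, where $u$ is bounded and $\det(u_{j\bar k})=e^u$. Then $g^n\geq\eps^{n-1}g\wedge(dd^c|w|^2)^{n-1}$. So $\Delta u$ is locally bounded, and $u$ is $C^1$.

By a theorem of Y.~Wang \cite{Wan12}, a weak solution with bounded Laplacian and positive H\"older continuous right-hand side has locally H\"older continuous second derivatives. By Schauder theory, $u$ is smooth. Applying $dd^c\log$ to the equation, we get $\Ric(g)=-g$.

The condition of being a subsolution involves only the volume form $e^\varphi\omega^n$. The largest such volume form is therefore independent of $\omega$ and invariant under biholomorphisms, and so is $g$.
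\end{proof}

\section{Completeness of the K\"ahler-Einstein metric}

In this section $X$ is complete hyperbolic, $\Delta_g=\tr_gdd^c$, and $C_1,C_2,\dots$ depend only on $n$. Since $g$ is not yet known to be complete, minimizing geodesics are not available. We use discs to obtain the comparison functions that we need.

\subsection{Supersolutions of the Laplace equation}
Fix $x\in X$ and $\kappa\geq0$. For $j\geq1$, let $z_j\in\D$, let $\nu_j$ be a finite positive measure with compact support in $\D$, and let $b_j$ be holomorphic on $\D$. Assume that
\begin{equation}\label{data}
\begin{gathered}
b_j(0)=0,\qquad b_j(z_j)=1,\qquad|b_j|\leq2,\\
\nu_j(\{z_j\})\to\infty,\qquad\int\big(P_z|b_j|^2-|b_j(z)|^2\big)\,d\nu_j(z)\leq\kappa.
\end{gathered}
\end{equation}
For $x'\in X$, let $W(x')\in[0,\infty]$ be the infimum of $\liminf T_{\nu_j}(f^j)$, taken over all subsequences of indices and all discs $f^j$ with $f^j(0)=x$ and $f^j(z_j)\to x'$. Then $W$ is lower semi-continuous and $W(x)=0$.

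\begin{lem}\label{super}
If a smooth function $\chi$ touches $W$ from below at $x'$, then
\[\Delta_g\chi(x')\leq n\kappa+4W(x').\]
\end{lem}
\begin{proof}
Without changing the $2$-jet of $\chi$ at $x'$, we may assume that $\chi$ is defined on $X$, equals $-1$ outside a compact set, and satisfies $\chi<W$ away from $x'$. Put $\Gamma_j(f)=\chi(f(z_j))$ on $\mathcal F_{\{x\}}$.

Along a subsequence there are discs at which $\Gamma_j-T_{\nu_j}\to0$. We may take them holomorphic near $\overline\D$, because $T_z(f_r)\leq T_{rz}(f)$, and $T_z(f)$ is continuous in $z$ when it is finite. Apply Proposition \ref{extremal} with $m_j\to0$ and $\eps=1/j$. We get sprays with cores $f^j$, and numbers $\tau_j$, such that the points $x_j=f^j(z_j)$ satisfy
\[0\leq T_{\nu_j}(f^j)\leq\tau_j\leq\chi(x_j)+o(1).\]
The points $x_j$ stay in a compact set, and $W\leq\chi$ at each of their limit points. Hence $x_j\to x'$ and $\limsup\tau_j\leq W(x')$.

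Let $\sigma_j$ be the Laplacian at $t=0$ of $\chi(F(z_j,t))$ for the $j$-th spray. Since $g$ is smooth, (c) with $b=b_j$ gives
\[\sigma_j+\int|b_j|^2\tr H(z,0)\,d\nu_j\leq n\int P_z|b_j|^2\,d\nu_j.\]
Now $\tr H=n+N(H)+U$. By (b) and \eqref{data},
\[\sigma_j+\nu_j(\{z_j\})\,N(H(z_j,0))\leq n\kappa+4\tau_j+4/j.\]
On the other hand, $|\sigma_j|\leq C_\chi(1+N(H(z_j,0)))$, with $C_\chi$ independent of $j$. It follows that $H(z_j,0)\to\mathrm{Id}$. Hence $\sigma_j\to\Delta_g\chi(x')$, and the lemma follows.
\end{proof}

We will use the standard equivalence of viscosity and potential-theoretic supersolutions for $\Delta_g$, see \cite{HL13}. Let $u$ be locally bounded and lower semi-continuous, and suppose that $\Delta_g\chi\leq C$ at every point where a smooth $\chi$ touches $u$ from below. Then $u-C\chi_0$ is superharmonic for any local solution of $\Delta_g\chi_0=1$. We write $\Delta_gu\leq C$ in this case.

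\subsection{Two comparison functions}
\begin{lem}\label{Wx}
For each $x\in X$ there is a lower semi-continuous function $W_x:X\to[0,1]$ with $W_x(x)=0$ and $\Delta_gW_x\leq C_1$, such that
\[k_X(x,\cdot)\leq C_2W_x^{1/2p}\quad\text{on }\{W_x<1\}.\]
\end{lem}
\begin{proof}
Take $z_j=1-2^{-j}$, $b_j(z)=z/z_j$, and let $\nu_j$ have mass $2^{k/2}$ at $z_k$ for $0\leq k\leq j$. Then \eqref{data} holds with an absolute constant $\kappa$. Put $W_x=\min\{W,1\}$. Lemma \ref{super} gives $\Delta_gW_x\leq C_1$.

By a theorem of Kobayashi \cite{Kob90}, $k_X$ is the integrated form of the norm
\[\hat F(v)=\sup|\xi(v)|,\qquad v\in T_{x'}X,\]
where $\xi\in T^*_{x'}X$ runs over the covectors with $|\xi(f'(0))|\leq1$ for all discs centered at $x'$. Apply Proposition \ref{holder} to the gains $|\xi(f'(0))|^{2p}$, and compose with automorphisms of $\D$. For every disc $f$ we get
\[(1-|z|^2)\hat F(f'(z))\leq T_z(f)^{1/2p}.\]

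Let $ds$ be hyperbolic arc length. There is an absolute constant $C$ such that
\[\int_{[z_k,z_{k+1}]}G(z,w)\,ds(z)\leq C\,G(z_k,w)\quad\text{for all }w\in\D.\]
Indeed, an automorphism reduces this to the bound $\int_0^{1/2}G(t,w)\,dt\leq C(1-|w|)$. By H\"older's inequality, it follows that
\[k_X(f(0),f(z_j))\leq C\sum_{k<j}T_{z_k}(f)^{1/2p}\leq C\sum_{k<j}2^{-k/4p}\,T_{\nu_j}(f)^{1/2p}\leq C_2T_{\nu_j}(f)^{1/2p}.\]
This proves the last assertion.
\end{proof}

\begin{lem}\label{laplace}
For each $x\in X$ we have $\Delta_g\,d_g(x,\cdot)^2\leq C_3$ on $\{d_g(x,\cdot)<1\}$.
\end{lem}
\begin{proof}
Let $\Sigma_j\subset\C$ be the open $1$-neighborhood of the segment $[0,j]$. Identify it with $\D$ by a Riemann map fixing $0$, and write $G_j$ for its Green function. In the coordinate of $\Sigma_j$, take $z_j=j$ and $b_j(z)=z/j$. Let $\nu_j$ be $j/2$ times Lebesgue measure on $[0,j]$, plus a mass $j$ at $z_j$.

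Comparison with the function $2(1-(\operatorname{Im}z)^2)$ gives $\int G_j(z,\cdot)\,dA\leq2$. By \eqref{PJ}, condition \eqref{data} holds with $\kappa=3$. In view of Lemma \ref{super}, it suffices to prove that $W=d_g(x,\cdot)^2$.

Let $l>d_g(x,x')$. There is a real analytic path $\gamma:[0,1]\to X$ from $x$ to $x'$ with speed less than $l$. For large $j$, the map $f^j(z)=\gamma(z/j)$ is defined on $\Sigma_j$, and $g((f^j)')\leq l^2/j^2$. So $T_{\nu_j}(f^j)\leq l^2(1+2/j)$, and $W(x')\leq l^2$.

Conversely, suppose that $f^j(0)=x$, $f^j(j)\to x'$, and $T_{\nu_j}(f^j)$ is bounded. Let $u_j=\int G_j(z,\cdot)\,d\nu_j(z)$, so that
\[T_{\nu_j}(f^j)=\int u_j\,g((f^j)')\,dA.\]
On each compact subset of $\bigcup_j\Sigma_j$, the functions $u_j/j$ are eventually bounded below by a positive constant. Hence the area of $f^j$ on that set tends to $0$. By tautness, $f^j\to x$ locally uniformly. In the same way, $f^j(j-\cdot)\to x'$.

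In the strip $\{|\operatorname{Im}z|<1\}$, the Green potential of half the Lebesgue measure on the real axis is $\pi(1-|\operatorname{Im}z|)$. Exhaust the strip by rectangles. For each $\eps>0$, monotonicity of Green functions then gives $R>0$ such that
\[u_j(s+is')\geq(1-\eps)\pi j(1-|s'|)\quad\text{for }R\leq s\leq j-R,\ |s'|\leq1-\eps.\]
By the Cauchy-Schwarz inequality on horizontal segments,
\[T_{\nu_j}(f^j)\geq(1-\eps)\int_{|s'|\leq1-\eps}(1-|s'|)\,d_g\big(f^j(R+is'),f^j(j-R+is')\big)^2\,ds'.\]
Letting $j\to\infty$ and then $\eps\to0$, we obtain $W(x')\geq d_g(x,x')^2$.
\end{proof}

\subsection{Comparison of the distances}
\begin{lem}\label{halve}
There is $s_0=s_0(n)>0$ with the following property. If $0<s\leq s_0$ and $d_g(x,y)\leq s$, then some $x'\in X$ satisfies
\[d_g(x',y)\leq s/2,\qquad k_X(x,x')\leq C_4s^{1/p}.\]
\end{lem}
\begin{proof}
Assume $s_0\leq\frac12$. Put $d=d_g(y,\cdot)$, $L=4C_3+4$ and $u=\exp(-Ld^2/s^2)$. With our conventions, $|\partial(d^2)|_g^2=d^2$ almost everywhere. By Lemma \ref{laplace}, on $\{s/2<d<2s\}$ we have, in the sense of distributions,
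\begin{equation}\label{barrier}
\Delta_gu\geq u\,\big(L^2d^2/s^4-LC_3/s^2\big)\geq e^{-4L}s^{-2}.
\end{equation}

Put $M=e^{-4L}/(2C_1s^2)$, and choose $s_0$ so that $M\geq1$. The upper semi-continuous function $u-MW_x$ is at least $e^{-L}$ at $x$. Wherever it is at least $e^{-L}$, we have $d\leq s$ and $W_x<1/M$. By Lemma \ref{Wx}, such points satisfy $k_X(x,\cdot)\leq C_4s^{1/p}$.

Closed $k_X$-balls are compact, so $u-MW_x$ attains its maximum at one of these points, say $x'$. If $d(x')>s/2$, then \eqref{barrier} gives $\Delta_g(u-MW_x)\geq\frac12e^{-4L}s^{-2}>0$ near $x'$. This contradicts the maximum principle.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
Let $0<s=d_g(x,y)\leq s_0$. Iterating Lemma \ref{halve}, we find points $x=x_0,x_1,\dots$ with
\[d_g(x_k,y)\leq2^{-k}s,\qquad k_X(x_k,x_{k+1})\leq C_4(2^{-k}s)^{1/p}.\]
Then $x_k\to y$, and summation gives $k_X(x,y)\leq C_5s^{1/p}$. For arbitrary $x$ and $y$, we cut a path joining them into arcs of length at most $s_0$. This gives the stated inequality with $\alpha=1/p$.

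In particular, closed $d_g$-balls are $k_X$-bounded, hence compact. So $g$ is complete. If $g'$ is another complete K\"ahler metric with $\Ric(g')=-g'$, then the Schwarz lemma for volume forms \cite{Yau78b,MY83}, applied in both directions, gives $g'^n=g^n$. Hence $g'=g$.
\end{proof}

\section{Applications}

\subsection{Negative holomorphic sectional curvature}
\begin{proof}[Proof of Theorem \ref{main4}]
By the Ahlfors-Schwarz lemma, $k_X$ dominates a positive multiple of the distance of the given metric, see \cite[Section 3.7]{Kob98}. So $X$ is complete hyperbolic, and Theorem \ref{main3} applies.
\end{proof}

\begin{cor}
Every complete K\"ahler manifold with sectional curvature at most $-1$ carries a complete K\"ahler-Einstein metric of negative Ricci curvature.
\end{cor}

\subsection{Pluricanonical forms}
\begin{proof}[Proof of Theorem \ref{main5}]
Choose a compactly supported function $\chi$ which is smooth outside $Z$ and equals $(n+1)\log|w|^2$ in coordinates centered at each point of $Z$. The metric induced by $g$ on $K_X$ has curvature $g$, and $(m-1)g+dd^c\chi\geq g$ for large $m$.

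Let $\sigma$ be a smooth compactly supported section of $K_X^{\otimes m}$ which is holomorphic near $Z$ and has the prescribed jets. Regard it as an $(n,0)$-form with values in $K_X^{\otimes(m-1)}$. Since $g$ is a complete K\"ahler metric, the $L^2$ existence theorem \cite{Dem82} gives a solution of $\bar\partial\sigma'=\bar\partial\sigma$ with $\int_X|\sigma'|^2e^{-\chi}g^n<\infty$. Then $\sigma'$ is holomorphic near $Z$ and vanishes to order at least $2$ on $Z$. So $\sigma-\sigma'$ is the required section. Quotients of such sections give the meromorphic functions.
\end{proof}

\end{document}
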